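# Estimation for high-dimensional vector autoregressions with arbitrary roots and non-Gaussian innovations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theory of least squares for vector autoregressions depends on the location of the roots. The estimator can be inconsistent under repeated explosive roots, and under unit roots the available guarantees can require a sample size quadratic in the dimension. This paper shows that optimal estimation needs no condition on the roots, and needs neither Gaussian nor independent innovations. For a $p$-dimensional autoregression of any fixed order with unknown innovation covariance, we estimate the inverse autocovariances by central blocks of an inverted sample moment matrix. Under sub-Gaussian martingale difference innovations with constant conditional covariance, the operator norm error is of order $(p/n)^{1/2}$ once $n$ exceeds a constant multiple of $p$. In particular, every linear dynamical system with bounded transition matrix and isotropic noise of this kind is identified from one trajectory at the minimax rate. Under fourth moment conditions the same holds up to logarithmic factors. We also obtain confidence intervals that are valid for all configurations of the roots.

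## 1 Introduction

Vector autoregressions are a basic model in econometrics, control and reinforcement learning. In these applications the dimension can be comparable to the length of the record, and stability is often not known in advance. Consider the $p$-vector series

$$y_t=\sum_{i=1}^kA_iy_{t-i}+\Sigma^{1/2}\varepsilon_t,\qquad t=1,\dots,n,\tag{1}$$

where $k$ is fixed, $\Sigma$ is positive definite, and $\varepsilon_t$ is a martingale difference sequence with identity conditional covariance. We observe $y_{1-k},\dots,y_n$, and the initial values are arbitrary random vectors. When $k=1$ and $\Sigma=I$, estimating $A=A_1$ is the standard problem of identifying a linear dynamical system from one trajectory; see Tsiamis et al. (2023) for a survey. We ask whether this can be done at the rate $(p/n)^{1/2}$ for all $A$ of bounded norm, without knowing the innovation distribution.

Existing results are mostly about least squares and are of two types. The first type excludes explosive roots. Jedra and Proutiere (2020) obtained sharp bounds for stable systems. Simchowitz et al. (2018) allowed unit roots, with a bound involving $\log\det\sum_{t<n}A^t(A^t)^\top$. For a single Jordan block with eigenvalue one, this term grows like $p^2\log n$. Related work includes Zhou and Tu (2026) on instance-specific bounds, Yang and Shin (2026) on heavy-tailed noise, and Holberg and Ditlevsen (2023) on uniform inference under cointegration.

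The second type allows explosive roots provided that each has geometric multiplicity one (Lai and Wei, 1983; Faradonbeh et al., 2018; Sarkar and Rakhlin, 2019). The closest result to ours is that of Sarkar and Rakhlin (2019). It assumes i.i.d. sub-Gaussian noise coordinates with a bounded density, and its constants depend on the Jordan decomposition of $A$. Without the multiplicity condition least squares is inconsistent, already for $A=1.1I_2$ (Nielsen, 2008; Sarkar and Rakhlin, 2019). Phillips and Magdalinos (2013) gave an instrumental variable remedy for common explosive roots in fixed dimension.

Our approach goes through the inverse autocovariances (Cleveland, 1972). Put $B_0=\Sigma^{-1/2}$, $B_i=-\Sigma^{-1/2}A_i$ for $1\le i\le k$, and $B_i=0$ otherwise. Define

$$B(\zeta)=\sum_iB_i\zeta^{-i},\qquad \Theta_h=\sum_iB_i^\top B_{i+h},\qquad \kappa=\max_{|\zeta|=1}\|B(\zeta)\|.\tag{2}$$

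For a stationary series, the $\Theta_h$ are the Fourier coefficients of the inverse spectral density, up to normalization. Unlike autocovariances, they are defined for all roots, and $\|\Theta_h\|\le\kappa^2$. Note that $\Theta_k=-\Sigma^{-1}A_k$.

We make three contributions. Firstly, under sub-Gaussian martingale differences, a closed-form estimator of $\Theta_h$ has error of order $\kappa^2(p/n)^{1/2}$. There is no logarithmic factor, and the required sample size does not depend on the coefficients. This answers the question above. Secondly, the estimator has a linear expansion that yields normal inference for all roots, with $p$ nearly as large as $n^{1/2}$. Thirdly, the rate holds up to logarithms under fourth moment conditions.

Section 2 defines the estimator. Sections 3 and 4 give the theory for sub-Gaussian and heavy-tailed innovations, and Section 5 discusses what remains open. The proofs are in the supplementary material that follows the references.

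*Notation.* We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_{\rm F}$ for the Frobenius norm, $M^*$ for the conjugate transpose and $\preceq$ for the semidefinite order. Let $[n]=\{1,\dots,n\}$, $x\vee y=\max(x,y)$ and $\mathbb E_t=\mathbb E(\cdot\mid\mathcal F_t)$. Positive constants $C,c$ depend only on $k$ and may change between occurrences.

## 2 Methodology

### 2.1 Two-sided autoregression formulation

Model (1) reads $\sum_iB_iy_{t-i}=\varepsilon_t$. For $1\le t\le n-k$, define the two-sided innovation

$$u_t=\sum_{i=0}^kB_i^\top\varepsilon_{t+i}=\sum_{|h|\le k}\Theta_hy_{t-h}.\tag{3}$$

Whatever the roots, $u_t$ is a moving average of order $k$ with $\mathbb E(u_tu_{t-h}^\top)=\Theta_h$. For fixed initial values, $\mathbb E(u_ty_s^\top)$ equals $I$ if $s=t$ and zero otherwise.

In the Gaussian case $u_t$ is therefore independent of all $y_s$ with $s\ne t$. Ogawara (1951) and Dufour and Torrès (2000) used this to reduce an autoregression to a regression with fixed design. That reduction fails for general innovations. For example, if $k=1$, the innovations take finitely many values and $A$ is generic, then $y_{t-1}$ and $y_{t+1}$ determine $u_t$ exactly.

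### 2.2 The estimator

Let $w=3k+1$ and $\mathcal I=\{k+1,\dots,n-k\}$. For $t\in\mathcal I$, stack $y_{t+k},\dots,y_{t-2k}$ into $z_t\in\mathbb R^{wp}$. Let $J_i$ be the selection matrix with $J_i^\top z_t=y_{t-i}$ for $-k\le i\le2k$. Our estimator is

$$\widehat\Theta_h=J_0^\top\widehat\Omega^{-1}J_h,\qquad\widehat\Omega=\frac1n\sum_{t\in\mathcal I}z_tz_t^\top,\qquad 0\le h\le k.\tag{4}$$

The window is long enough that $u_t$ and $u_{t-h}$ are both linear functions of $z_t$. Define the remainder $R_h$ by

$$\widehat\Theta_h-\Theta_h=\Theta_h-\frac1n\sum_{t\in\mathcal I}u_tu_{t-h}^\top+R_h.\tag{5}$$

The leading term involves only the moving average $u_t$. The main task is to bound $R_h$, although $\widehat\Omega$ may be exponentially ill-conditioned and need not concentrate.

**Remark 1.** For stationary series, the relation between inverse covariance matrices and interpolation is classical; see Bhansali (1990). The use of extra lags resembles Toda and Yamamoto (1995), and (5) has the form of the expansion for debiased precision matrices in Janková and van de Geer (2015). Our bound on $R_h$ comes from downweighting the frequencies at which a linear combination of $z_t$ is largest. These weights appear only in the proofs, so (4) has no tuning parameter.

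## 3 Theoretical results with sub-Gaussian innovations

We use two conditions, both on the innovations alone.

**Condition 1.** The sequence $\varepsilon_t$ is adapted to a filtration $\{\mathcal F_t\}$, with $\mathbb E_{t-1}\varepsilon_t=0$ and $\mathbb E_{t-1}(\varepsilon_t\varepsilon_t^\top)=I$.

**Condition 2.** For some $K\ge1$, $\mathbb E_{t-1}\exp(a^\top\varepsilon_t)\le\exp(K^2\|a\|^2/2)$ for all $a\in\mathbb R^p$ and $t\in[n]$.

**Remark 2.** The coordinates of $\varepsilon_t$ may be dependent or discrete, and its conditional law may change with the past. The initial values may depend on the whole innovation sequence, so noncausal stationary solutions of (1) are included.

**Theorem 1.** *Let Conditions 1 and 2 hold. Let $\delta\in(0,1/2)$, $q=p+\log(1/\delta)$ and $n\ge CK^{10}q$. With probability at least $1-\delta$, $\widehat\Omega$ is invertible and, for all $0\le h\le k$,*

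*(i) $\|R_h\|\le CK^6\kappa^2(q/n)\log^2(n/q)$;*

*(ii) $\|\widehat\Theta_h-\Theta_h\|\le CK^2\kappa^2(q/n)^{1/2}$.*

When $k=1$ and $\Sigma=I$, we have $\Theta_1=-A$ and $\kappa\le1+\|A\|$. This gives the following corollary.

**Corollary 1.** *Let $k=1$, $\Sigma=I$ and $\widehat A=-\widehat\Theta_1$. Under the conditions of Theorem 1, for every $A\in\mathbb R^{p\times p}$, with probability at least $1-\delta$,*

$$\|\widehat A-A\|\le CK^2(1+\|A\|)^2\sqrt{\frac{p+\log(1/\delta)}n}.$$

A matching lower bound in $p$, $n$ and $\delta$ is known (Simchowitz et al., 2018). We record a version with a short proof.

**Proposition 1.** *Let $k=1$, $\Sigma=I$, $y_0=0$, $\delta\le1/8$ and $n\ge q$, and let the $\varepsilon_t$ be i.i.d. $N(0,I)$. For every estimator $\widetilde A$ there is an $A$ with $\|A\|\le1/2$ such that $\mathbb P\{\|\widetilde A-A\|\ge c(q/n)^{1/2}\}\ge\delta$.*

**Remark 3.** Fix $M\ge1/2$ and $K\ge1$. Over all $\|A\|\le M$ and all innovations satisfying Conditions 1 and 2, the minimax sample size for a small error $\epsilon$ is thus of exact order $\{p+\log(1/\delta)\}/\epsilon^2$. Long Jordan blocks, repeated explosive roots and non-Gaussian dependent noise do not change this order.

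Theorem 1(i) also gives inference, with $\Sigma$ unknown. Fix $h$ and unit vectors $a,a'$, and put

$$X_t=a^\top(u_tu_{t-h}^\top-\Theta_h)a',\qquad\widehat X_t=a^\top(\hat u_{t,0}\hat u_{t,h}^\top-\widehat\Theta_h)a',\qquad\hat u_{t,h}=J_h^\top\widehat\Omega^{-1}z_t.$$

For i.i.d. innovations let $\sigma^2=\sum_{|l|\le2k}\mathbb E(X_tX_{t+l})$. Let $\hat\sigma^2=n^{-1}\sum\widehat X_t\widehat X_{t'}$, summed over $t,t'\in\mathcal I$ with $|t-t'|\le2k$.

**Corollary 2.** *Consider any sequence of models (1) with i.i.d. innovations satisfying Conditions 1 and 2 for a fixed $K$. If $p\log^2n=o(n^{1/2})$ and $\sigma/\kappa^2$ is bounded away from zero, then $n^{1/2}a^\top(\widehat\Theta_h-\Theta_h)a'/\hat\sigma\to N(0,1)$ in distribution. The condition on $\sigma$ holds automatically if $k=h=1$, $\Sigma=I$ and $\|A\|$ is bounded.*

The coefficients may vary with $n$, so the resulting intervals are valid uniformly over stable, unit and explosive roots.

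## 4 Theoretical results with heavy-tailed innovations

We now replace Condition 2 by a moment condition.

**Condition 3.** For some $K\ge1$, all unit vectors $a$ and all $t\in[n]$, $\mathbb E_{t-1}(a^\top\varepsilon_t)^4\le K^4$ and $\mathbb E_{t-1}(\|\varepsilon_t\|^2-p)^2\le K^4p$.

**Theorem 2.** *Let Conditions 1 and 3 hold. Let $\delta\in(0,1/2)$, $\Lambda=\log(n/\delta)$ and $n\ge CK^4p\Lambda^{10}/\delta$. With probability at least $1-\delta$, $\widehat\Omega$ is invertible and*

$$\max_{0\le h\le k}\|\widehat\Theta_h-\Theta_h\|\le CK^2\kappa^2\Lambda^5\sqrt{\frac p{n\delta}}.$$

**Remark 4.** Condition 3 holds when the coordinates of $\varepsilon_t$ are conditionally independent with bounded conditional fourth moments. By Proposition 1, at a fixed confidence level $\widehat A$ is then minimax optimal up to logarithms, in both the error and the required sample size. The estimator is the same as in Section 3, and the data are not truncated.

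## 5 Discussion

Three questions remain. The first concerns constants and logarithms. We do not claim that the dependence on $K$ and $\|A\|$ in Corollary 1 is optimal, nor the dependence on $\Lambda$ and $\delta$ in Theorem 2.

The second concerns adaptation. Our rate is optimal in the worst case, but least squares converges faster for some systems with unit or simple explosive roots. It would be useful to have one estimator with both properties.

The third concerns unknown $\Sigma$. Our theorems then estimate the $\Theta_h$, including $\Sigma^{-1}A_k$. Recovering the $A_i$ themselves also requires choosing a spectral factor, which we have not addressed.

# Supplementary material

Section A contains a reduction common to both theorems. Sections B and C prove the results of Sections 3 and 4. It is enough to obtain failure probability $C\delta$, since rescaling $\delta$ changes only constants.

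## A Reduction to the frequency domain

Put $\Delta_h=n^{-1}\sum_{t\in\mathcal I}z_tu_{t-h}^\top-J_h$.

**Lemma S.1.** *If $\widehat\Omega$ is invertible, then $R_h=\Delta_0^\top\widehat\Omega^{-1}\Delta_h$ and $\hat u_{t,h}-u_{t-h}=-\Delta_h^\top\widehat\Omega^{-1}z_t$.*

*Proof.* By (3), $u_{t-h}=L_h^\top z_t$ with $L_h^\top=\sum_i\Theta_{i-h}J_i^\top$. Hence $J_h=\widehat\Omega L_h-\Delta_h$, which gives the second identity. Also $L_0^\top J_h=J_0^\top L_h=\Theta_h$, because $\Theta_{-h}=\Theta_h^\top$. Therefore

$$\Delta_0^\top\widehat\Omega^{-1}\Delta_h=(\widehat\Omega L_0-J_0)^\top\widehat\Omega^{-1}(\widehat\Omega L_h-J_h)=L_0^\top\widehat\Omega L_h-2\Theta_h+\widehat\Theta_h=R_h.\qquad\square$$

We will show, for a suitable $N\le n$, that with high probability

$$\|v\|^2\le C\kappa^2\,v^\top\widehat\Omega v,\qquad(v^\top\Delta_ha)^2\le C\kappa^2\frac Nn\,v^\top\widehat\Omega v\tag{S.1}$$

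for all $v\in\mathbb R^{wp}$, all unit $a\in\mathbb R^p$ and $0\le h\le k$. Then $\widehat\Omega$ is invertible, and Lemma S.1 gives

$$\|\widehat\Omega^{-1/2}\Delta_h\|^2\le C\kappa^2N/n,\qquad\|R_h\|\le C\kappa^2N/n.\tag{S.2}$$

In proving (S.1) we may assume that $B(\zeta)$ is invertible on the unit circle. Indeed, replace $A_i$ by $\rho^iA_i$, keeping the innovations and initial values. This replaces $B(\zeta)$ by $B(\zeta/\rho)$, which is invertible on the circle for all but finitely many $\rho>0$. If (S.1) has probability at least $1-C\delta$ along a sequence $\rho\uparrow1$, then with at least that probability it holds infinitely often. By continuity it then holds at $\rho=1$.

Let $\zeta_j=\exp(2\pi\mathrm ij/n)$, and write $\tilde x_j=n^{-1/2}\sum_{t=1}^n\zeta_j^{-t}x_t$ for $j\in[n]$. Extend $\varepsilon_1,\dots,\varepsilon_n$ periodically. The recursion (1) then has a unique $n$-periodic solution $y_t^\circ$, given by $\tilde y_j^\circ=B(\zeta_j)^{-1}\tilde\varepsilon_j$. Define $z_t^\circ$ from it as in Section 2.2.

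For $v\in\mathbb R^{wp}$, define $s\in\mathbb R^n$ by $s_t=v^\top z_t$ for $t\in\mathcal I$ and $s_t=0$ otherwise. Put $\eta_t=s_t-v^\top z_t^\circ$. The difference $y_t-y_t^\circ$ solves the homogeneous recursion. By the Cayley–Hamilton theorem for the companion matrix, its coordinates satisfy one fixed monic scalar recursion of order $kp$. So does $(\eta_t)_{t\in\mathcal I}$. Hence $\eta$ lies in a *deterministic* subspace of $\mathbb R^n$ of dimension at most $kp+2k$.

Let $\vartheta\in\mathbb R^r$, where $p\le r\le Cp$, consist of $v$ and the coordinates of $\eta$ in a fixed basis of that subspace. It is a random linear function of $v$. With $v(\zeta)=\sum_i\zeta^{-i}J_i^\top v$, define

$$\xi_j=\begin{pmatrix}\tilde\varepsilon_j\\1\end{pmatrix},\quad F_j=\big(v(\zeta_j)^\top B(\zeta_j)^{-1},\ \tilde\eta_j\big),\quad U_j=\zeta_j^{-h}\big(B(\zeta_j)^*,\ 0\big),\quad g_j=a^\top U_j.$$

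Then $F_j=\vartheta^\top\Phi_j$ for deterministic matrices $\Phi_j\in\mathbb C^{r\times(p+1)}$, and $\|g_j\|\le\|U_j\|\le\kappa$.

The Fourier transform of $s$ is $F_j\xi_j$. The transform of the periodic version of $a^\top u_{t-h}$, which agrees with the original for $t\in\mathcal I$, is $g_j\xi_j$. Moreover, $F_jg_j^*=\zeta_j^hv(\zeta_j)^\top a$, and these terms sum to $nv^\top J_ha$. Parseval's identity now gives

$$nv^\top\widehat\Omega v=\|s\|^2=\sum_j|F_j\xi_j|^2,\qquad nv^\top\Delta_ha=\sum_jF_j(\xi_j\xi_j^*-I)g_j^*.\tag{S.3}$$

We also have

$$\|F_j\|\ge\|v(\zeta_j)\|/\kappa,\qquad|F_jg_j^*|^2\le\|v(\zeta_j)\|^2\le w\|v\|^2,\qquad\sum_j\|v(\zeta_j)\|^2=n\|v\|^2.\tag{S.4}$$

**Lemma S.2.** *Let $N\le n$. Suppose that for each $v\ne0$ there are weights $\omega_j\in[0,1]$, possibly depending on the data, such that for all unit $a$ and all $h$,*

*(a) $n\|v\|^2\le C\kappa^2\|s\|^2$;*

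*(b) $|\mathrm{Re}\sum_j\omega_jF_j(\xi_j\xi_j^*-I)g_j^*|\le C\kappa N^{1/2}\|s\|$;*

*(c) $\sum_j(1-\omega_j)\le CN$ and $\sum_j(1-\omega_j)|g_j\xi_j|^2\le C\kappa^2N$.*

*Then (S.1) holds.*

*Proof.* The first inequality in (S.1) is (a). The second sum in (S.3) is real, and we split it using $\omega_j$ and $1-\omega_j$. The first part is bounded by (b). By Cauchy–Schwarz, (S.4) and (c), the second part has modulus at most $C\kappa N^{1/2}\|s\|+CN\|v\|$. Now use (a) and $N\le n$. $\square$

## B Proofs of the results in Section 3

### B.1 Proof of Theorem 1

We need two lemmas. For an array $f=(f_j)_{j\in[n]}$ of row vectors in $\mathbb C^{p+1}$, write $f\xi=(f_j\xi_j)_j$, $\|f\|_2^2=\sum_j\|f_j\|^2$ and $\|f\|_\infty=\max_j\|f_j\|$.

The first lemma is an inequality of Hanson–Wright type. Ziemann (2025) also uses backward conditioning in place of decoupling to prove such an inequality.

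**Lemma S.3.** *Let Conditions 1 and 2 hold, let $f,f'$ be deterministic arrays, and put $\mu_j=\|f_j\|\|f'_j\|$. For $x>0$, with probability at least $1-4e^{-x}$,*

$$\Big|\mathrm{Re}\sum_jf_j(\xi_j\xi_j^*-I)f_j'^*\Big|\le CK^2\Big\{\Big(x\sum_j\mu_j^2\Big)^{1/2}+x\max_j\mu_j\Big\}.$$

*In particular, $\|f\xi\|^2\le CK^2(\|f\|_2^2+x\|f\|_\infty^2)$ with the same probability.*

*Proof.* Rescale each pair so that $\|f_j\|^2=\|f_j'\|^2=\mu_j$. By polarization it suffices to treat $f'=f$, with failure probability $2e^{-x}$.

Identify $\mathbb C^n$ with $\mathbb R^{2n}$. Then $f\xi=W_n$, where $W_t=W_0+\sum_{i\le t}M_i\varepsilon_i$ with deterministic $W_0$ and $M_i$. Put $V_t=M_tM_t^\top$ and $S_t=\sum_{i>t}V_i$. Let $D$ be diagonal, with entry $\mu_j$ on both coordinates belonging to $j$. Since $\mathbb E(\tilde\varepsilon_j\tilde\varepsilon_l^*)=1\{j=l\}I$,

$$S_0\preceq D,\qquad\mathrm{tr}\,V_t\le\frac1n\sum_j\mu_j,\qquad\mathbb E\|W_n\|^2=\sum_j\mu_j,\qquad\mathbb E(W_n^\top DW_n)=\sum_j\mu_j^2.$$

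Let $\gamma=8K^2$ and $0<|\lambda|\le c/(K^2\max_j\mu_j)$. Define $P_t=\lambda(I-\gamma\lambda S_t)^{-1}$, so that $P_n=\lambda I$. For small $c$ we have $\|P_t\|\le2|\lambda|$ and $P_t\preceq\lambda I+2\gamma\lambda^2D$. The Woodbury identity gives, for either sign of $\lambda$,

$$P_{t-1}=P_t+\gamma P_tM_t(I-\gamma M_t^\top P_tM_t)^{-1}M_t^\top P_t\succeq P_t+4K^2P_tV_tP_t.$$

Expand $W_t^\top P_tW_t=W_{t-1}^\top P_tW_{t-1}+2W_{t-1}^\top P_tM_t\varepsilon_t+Q_t$, where $Q_t=\varepsilon_t^\top M_t^\top P_tM_t\varepsilon_t$. Condition 2 gives

$$\{\mathbb E_{t-1}\exp(4W_{t-1}^\top P_tM_t\varepsilon_t)\}^{1/2}\le\exp(4K^2W_{t-1}^\top P_tV_tP_tW_{t-1}).$$

The matrix $M_t^\top P_tM_t$ has nuclear norm at most $2|\lambda|\mathrm{tr}\,V_t$. Diagonalizing it shows that $Q_t$ has conditional sub-exponential norm at most $CK^2|\lambda|\mathrm{tr}\,V_t\le Cc$. Thus

$$\{\mathbb E_{t-1}\exp(2Q_t)\}^{1/2}\le\exp\{\mathrm{tr}(P_tV_t)+CK^4\lambda^2(\mathrm{tr}\,V_t)^2\}.$$

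By Cauchy–Schwarz and the last three displays,

$$\mathbb E_{t-1}\exp(W_t^\top P_tW_t)\le\exp\{W_{t-1}^\top P_{t-1}W_{t-1}+\mathrm{tr}(P_tV_t)+CK^4\lambda^2(\mathrm{tr}\,V_t)^2\}.$$

Iterate from $t=n$ down to $t=1$, and use $P_t\preceq\lambda I+2\gamma\lambda^2D$ and $\sum_t(\mathrm{tr}\,V_t)^2\le\sum_j\mu_j^2$. We obtain

$$\mathbb E\exp(\lambda\|W_n\|^2)\le\exp\Big(\lambda\sum_j\mu_j+CK^4\lambda^2\sum_j\mu_j^2\Big).$$

Chernoff's bound finishes the proof. $\square$

Let $\mathcal G$ be the deterministic class of arrays

$$G_j=\frac{F_j}{(\|F_j\|^2+\tau^2)^{1/2}},\qquad F_j=\vartheta^\top\Phi_j,\quad\vartheta\in\mathbb R^r,\ \tau>0.$$

Its entropy has a bound that does not involve the sizes of the $\Phi_j$.

**Lemma S.4.** *For $0<\epsilon\le1$, there is a subset of $\mathcal G$ of size at most $(C/\epsilon)^{r+1}$ which contains, for each $G\in\mathcal G$, some $G'$ with $\sum_j\|G_j-G_j'\|\le\epsilon n$.*

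*Proof.* View $(F_j,\tau)$ as a vector in $\mathbb R^{2p+3}$. Associate with $(\vartheta,\tau)$ the set $\{(j,x):\langle x,(F_j,\tau)\rangle>0\}$. These are positivity sets of functions in a linear space of dimension at most $r+1$, so their VC dimension is at most $r+1$.

Take $j$ uniform on $[n]$ and $x$ independent standard normal. The probability of the symmetric difference of two such sets is the average angle between $(F_j,\tau)$ and $(F_j',\tau')$, divided by $\pi$. This is at least $(\pi n)^{-1}\sum_j\|G_j-G_j'\|$.

By Haussler (1995), a class of VC dimension $V$ contains at most $e(V+1)(2e/\epsilon')^V$ sets whose pairwise symmetric differences have probability at least $\epsilon'$. Apply this with $\epsilon'=\epsilon/\pi$ to a maximal $\epsilon n$-separated subset of $\mathcal G$. $\square$

We turn to the theorem. Put $\ell=\log(n/q)$, $\beta=(q/n)^{1/2}$ and $m=\lceil C_0K^4q\ell\rceil$, where $C_0$ is a large constant. The sample size assumption ensures that $\ell\ge1$, $2wm\le n$ and $N:=K^2m\ell\le n$.

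**Step 1: the good event.** For $i\ge0$, let $\mathcal G_i$ be the subset in Lemma S.4 with $\epsilon n=4^{-i}\beta q$. Then $\log|\mathcal G_i|\le Cq(\ell+i)$.

Consider a pair $(G',G'')\in\mathcal G_i\times\mathcal G_{i+1}$ with $\sum_j\|G_j''-G_j'\|\le2\cdot4^{-i}\beta q$. Its *link* is the array $f$ obtained from $G''-G'$ by setting to zero all entries of norm above $2^{-i}\beta$. At most $2^{1-i}q$ entries are deleted. Also $\|f\|_\infty\le2^{-i}\beta$ and $\|f\|_2^2\le2\cdot8^{-i}\beta^2q$.

With probability at least $1-Ce^{-q}\ge1-C\delta$, the following hold for all unit $a$ and all $h$.

- **(E1)** Every link at every level $i$ satisfies $\|f\xi\|\le CK2^{-i}\beta\{q(\ell+i)\}^{1/2}$.
- **(E2)** Let $f$ be obtained from a member of $\mathcal G_0$ by setting at most $4q$ entries to zero, with $\|f\|_2^2\le2m$. Then $\big|\|f\xi\|^2-\|f\|_2^2\big|\le m/8$ and $|\mathrm{Re}\sum_jf_j(\xi_j\xi_j^*-I)g_j^*|\le\kappa m$.
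- **(E3)** We have $\|g\xi\|^2\le CK^2\kappa^2n$, and $\sum_{j\in T}|g_j\xi_j|^2\le CK^2\kappa^2m\ell$ for all $T\subset[n]$ with $|T|\le2m$.

Each statement follows from Lemma S.3 and a union bound. For (E1), take $x=Cq(\ell+i)$. In (E2) there are at most $e^{Cq\ell}$ arrays. Taking $x=Cq\ell$ gives deviations at most $Cm/C_0^{1/2}$ and $C\kappa m/C_0^{1/2}$, with $C$ independent of $C_0$. For (E3), take $x=Cm\ell$. The expressions involving $a$ are seminorms or squared seminorms in $a$. It therefore suffices to bound them on a $1/2$-net of the sphere, which has at most $5^p$ points.

**Step 2: the weights.** Work on this event and fix $v\ne0$. By (S.4), $F_j\ne0$ for all but at most $3k$ indices. By continuity we can choose $\tau>0$ such that the corresponding $G\in\mathcal G$ has $\|G\|_2^2=m$.

Let $G^i\in\mathcal G_i$ approximate $G$ as in Lemma S.4. Let $\mathcal E$ be the set of indices deleted in at least one of the links of $(G^i,G^{i+1})$, $i\ge0$. Then $|\mathcal E|\le4q$. Let $f$ and $f^\star$ be $G^0$ and $G$, respectively, with the entries in $\mathcal E$ set to zero. Outside $\mathcal E$, the links sum to $G-G^0$. Hence (E1) gives

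$$\|(f^\star-f)\xi\|\le CK\beta(q\ell)^{1/2},\qquad\sum_j\|f_j^\star-f_j\|\le\beta q.\tag{S.5}$$

All entries have norm at most one, so $\big|\|f\|_2^2-m\big|\le6q\le m/8$. Thus (E2) yields $\|f\xi\|^2\ge3m/4$. For large $C_0$, (S.5) then yields $\|f^\star\xi\|\ge m^{1/2}/2$. Define

$$\omega_j=1\{j\notin\mathcal E\}\,\tau/(\|F_j\|^2+\tau^2)^{1/2}.$$

Since $\omega_jF_j=\tau f_j^\star$ and $\omega_j\le1$,

$$\|s\|\ge\tau\|f^\star\xi\|\ge\tau m^{1/2}/2.\tag{S.6}$$

**Step 3: proof of (i).** We verify the conditions of Lemma S.2. By (S.4),

$$m=\sum_j\frac{\|F_j\|^2}{\|F_j\|^2+\tau^2}\ge\sum_j\frac{\|v(\zeta_j)\|^2}{\|v(\zeta_j)\|^2+\kappa^2\tau^2}\ge\frac{n\|v\|^2}{w\|v\|^2+\kappa^2\tau^2}.$$

As $2wm\le n$, we get $n\|v\|^2\le2\kappa^2\tau^2m\le8\kappa^2\|s\|^2$. This is (a).

By (E2), (E3), (S.5) and (S.6), the left side of (b) is at most

$$\tau\{\kappa m+\|(f^\star-f)\xi\|\|g\xi\|+\kappa\beta q\}\le\tau\kappa(m+CK^2q\ell^{1/2}+q)\le C\kappa m^{1/2}\|s\|.$$

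For $j\notin\mathcal E$ we have $\omega_j=(1-\|G_j\|^2)^{1/2}\ge1-\|G_j\|^2$. Thus $\sum_j(1-\omega_j)\le m+4q\le2m$. It follows that $\sum_j(1-\omega_j)|g_j\xi_j|^2$ is at most the sum of the $2m$ largest values of $|g_j\xi_j|^2$. So (E3) gives (c).

Consequently (S.2) holds with $N\le CK^6q\ell^2$, which proves (i).

**Step 4: proof of (ii).** The variable $X_t$ of Section 3 is $\mathcal F_{t+k}$-measurable. Given $\mathcal F_{t-k-1}$, it has mean zero. Under the same conditioning, $a^\top u_t$ and $u_{t-h}^\top a'$ are sub-Gaussian with variance proxy at most $K^2\|\Theta_0\|\le K^2\kappa^2$. So $X_t$ has conditional sub-exponential norm at most $CK^2\kappa^2$.

Along each residue class modulo $2k+1$, the $X_t$ are therefore sub-exponential martingale differences. Apply Bernstein's inequality and take a union bound over $1/4$-nets for $a$ and $a'$. With probability at least $1-C\delta$,

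$$\Big\|\sum_{t\in\mathcal I}(u_tu_{t-h}^\top-\Theta_h)\Big\|\le CK^2\kappa^2(nq)^{1/2}.$$

Since $|\mathcal I|=n-2k$, the leading term in (5) has norm at most $CK^2\kappa^2(q/n)^{1/2}$. Finally, $n/q\ge K^{10}$ implies $K^4\ell^2\le C(n/q)^{1/2}$, so (i) gives the same bound for $R_h$. $\square$

### B.2 Proof of Proposition 1

Take $A=\gamma xe_1^\top$, where $e_1$ is the first coordinate vector, $\|x\|\le1$ and $\gamma=c(q/n)^{1/2}\le1/2$. The first coordinate of $y_t$ has second moment at most $4/3$. Hence the Kullback–Leibler divergence between any two such models is at most $8n\gamma^2/3=8c^2q/3$.

If $p\le10\log(1/\delta)$, use $x=\pm e_1$. For small $c$, the Bretagnolle–Huber inequality gives testing error at least $\delta^{1/3}/4\ge\delta$. Otherwise $p>20$ and $q\le1.1p$. Fano's inequality, applied to $2^p$ points of the unit ball that are $1/2$-separated, gives testing error at least $1/2$. In both cases the candidate matrices are $\gamma/2$-separated in operator norm, and the claim follows. $\square$

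### B.3 Proof of Corollary 2

By (5) and Theorem 1(i),

$$n^{1/2}a^\top(\widehat\Theta_h-\Theta_h)a'=-n^{-1/2}\sum_{t\in\mathcal I}X_t+o_p(\kappa^2).$$

The variables $X_t/\kappa^2$ are stationary and $2k$-dependent, with bounded fourth moments and long-run variance bounded away from zero. The central limit theorem for such arrays (Berk, 1973) gives the result with $\sigma$ in place of $\hat\sigma$.

By Lemma S.1 and (S.2), for any unit $a$ and any $h$,

$$\sum_{t\in\mathcal I}\{a^\top(\hat u_{t,h}-u_{t-h})\}^2=n\|\widehat\Omega^{-1/2}\Delta_ha\|^2=O_p(\kappa^2p\log^2n)=o_p(\kappa^2n^{1/2}).$$

The corresponding sum of fourth powers is thus $o_p(\kappa^4n)$. Cauchy–Schwarz and Theorem 1(ii) give $n^{-1}\sum_t(\widehat X_t-X_t)^2=o_p(\kappa^4)$. Applying Chebyshev's inequality to the averages of $X_tX_{t+l}$, we obtain $\hat\sigma^2-\sigma^2=o_p(\kappa^4)$.

For the last assertion, $u_t=\varepsilon_t-A^\top\varepsilon_{t+1}$. In $\sum_tX_t$, products of innovations at different lags are uncorrelated. Keeping lags one and two gives

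$$\sigma^2\ge\|aa'^\top+Aaa'^\top A^\top\|_{\rm F}^2+\|Aa\|^2\ge(1-\|A\|\|Aa\|)_+^2+\|Aa\|^2\ge\frac1{1+\|A\|^2}.\qquad\square$$

## C Proof of the result in Section 4

Put $b=2K^2(np/\delta)^{1/2}\ge2p$. The sample size assumption says that $n\ge Cb\Lambda^5$ for a large $C$. We need three lemmas.

**Lemma S.5.** *On an enlarged probability space there is a sequence $\varepsilon_t'$ that satisfies Condition 1 and equals $\varepsilon_t$ for all $t\in[n]$ with probability at least $1-2\delta$, such that*

$$\|\varepsilon_t'\|^2\le4b,\qquad\big\|\mathbb E_{t-1}(\|\varepsilon_t'\|^2\varepsilon_t'\varepsilon_t'^\top)\big\|\le CK^4p.$$

*Proof.* For $x>b$ we have $x\le4(x-p)^2/b$. Condition 3 then gives $\mathbb E_{t-1}(\|\varepsilon_t\|^21\{\|\varepsilon_t\|^2>b\})\le4K^4p/b=\delta b/n$.

Let $\mathcal D_t$ be the event that $\|\varepsilon_t\|^2>b$ or that an independent coin with success probability $\delta/n$ succeeds. Its conditional probability lies in $[\delta/n,2\delta/n]$. Given the past and $\mathcal D_t$, let $\varepsilon_t$ have mean $\mu$ and covariance with orthonormal eigenpairs $(\lambda_i,\psi_i)$. Then $\|\mu\|^2+\sum_i\lambda_i\le b+p\le2b$.

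On $\mathcal D_t$, set $\varepsilon_t'=\mu+\sum_i\pm\lambda_i^{1/2}\psi_i$ with independent uniform signs. Otherwise set $\varepsilon_t'=\varepsilon_t$. Add the coins and signs up to time $t$ to $\mathcal F_t$. The first two conditional moments are unchanged, and $\|\varepsilon_t'\|^2\le4b$. For unit $a$, Cauchy–Schwarz gives $\mathbb E_{t-1}\{\|\varepsilon_t\|^2(a^\top\varepsilon_t)^2\}\le K^4p$. The replacement adds at most $(4b)^2\cdot2\delta/n=128K^4p$. $\square$

From now on we replace $\varepsilon_t$ by $\varepsilon_t'$, keeping the initial values.

We use the matrix Freedman inequality (Tropp, 2011, Corollary 1.3). Let $Z_t$ be $d_1\times d_2$ martingale differences with $\|Z_t\|\le R$. Their two predictable variations are $\sum_t\mathbb E_{t-1}Z_tZ_t^*$ and $\sum_t\mathbb E_{t-1}Z_t^*Z_t$. The probability that both have norm at most $V$ while $\|\sum_tZ_t\|\ge x$ is at most

$$(d_1+d_2)\exp\{-x^2/(2V+2Rx/3)\}.$$

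We always take $x=C\{(V\Lambda)^{1/2}+R\Lambda\}$. The dimensions and the number of applications below are at most $Cn^3$, so the total failure probability is at most $C\delta$.

For an array $H=(H_j)$ of complex matrices with $p+1$ columns and at most $n$ rows, define

$$[H]^2=\Big\|\sum_jH_jH_j^*\Big\|\vee\max_j\|H_j\|_{\rm F}^2.$$

**Lemma S.6.** *Let $H,H'$ be deterministic arrays, and put $\varsigma=[(\|H_j'\|_{\rm F}H_j)_j]\vee[(\|H_j\|_{\rm F}H_j')_j]$. With probability at least $1-C\delta$,*

*(i) $\|\sum_jH_j\xi_j\xi_j^*H_j^*\|\le C\Lambda[H]^2$;*

*(ii) $\|\sum_jH_j(\xi_j\xi_j^*-I)H_j'^*\|\le C\Lambda^2\varsigma+C\Lambda^{5/2}(b/n)^{1/2}[H][H']$.*

*Proof.* Let $\dot H_j$ consist of the first $p$ columns of $H_j$. Write $Y=(H_1\xi_1,\dots,H_n\xi_n)=\sum_{t=0}^nY_t$. Here $Y_0$ is deterministic, and for $t\ge1$ the $j$th column of $Y_t$ is $n^{-1/2}\zeta_j^{-t}\dot H_j\varepsilon_t$. Then $\|Y_0\|\le[H]$ and $\|Y_t\|^2\le4b[H]^2/n$.

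The conditional second moments of $Y_t$ are deterministic. By orthogonality of the Fourier basis, for every fixed matrix $X$,

$$\sum_{t\ge1}\mathbb E(Y_tXY_t^*)=\sum_jX_{jj}\dot H_j\dot H_j^*,\qquad\sum_{t\ge1}\mathbb E(Y_t^*Y_t)=\mathrm{diag}(\|\dot H_j\|_{\rm F}^2).\tag{S.7}$$

Fix a family of disjoint intervals $\mathcal T\subset\{0,\dots,n\}$. Put $Y_{\mathcal T}=\sum_{t\in\mathcal T}Y_t$, with columns $Y_{\mathcal T,j}$. Apply Freedman's inequality to the matrix formed by placing the $Y_{\mathcal T}$ side by side, after removing $Y_0$. By (S.7), both variations have norm at most $[H]^2$. Apply it also to the vector formed by stacking the $Y_{\mathcal T,j}$. Its variations have norm at most $\|H_j\|_{\rm F}^2$, and its increments have norm at most $2(b/n)^{1/2}\|H_j\|_{\rm F}$. Since $b\Lambda\le n$, we obtain

$$\Big\|\sum_{\mathcal T}Y_{\mathcal T}Y_{\mathcal T}^*\Big\|\le C\Lambda[H]^2,\qquad\sum_{\mathcal T}\|Y_{\mathcal T,j}\|^2\le C\Lambda\|H_j\|_{\rm F}^2\quad(j\in[n]).\tag{S.8}$$

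Taking a single interval proves (i).

For (ii), define $Y_t'$ from $H'$ in the same way. The matrix to be bounded equals

$$\sum_{t\ge1}\{Y_tY_t'^*-\mathbb E(Y_tY_t'^*)\}+\sum_{i<t}Y_iY_t'^*+\sum_{i>t}Y_iY_t'^*.$$

The first sum has increments of norm at most $8(b/n)[H][H']$ and variations of norm at most $4(b/n)[H]^2[H']^2$. Its norm is therefore at most $C(b\Lambda/n)^{1/2}[H][H']$.

For the second sum, each pair $i<t$ lies in the left half $\mathcal T$ and the right half $\mathcal T'$ of a unique dyadic interval. There are at most $C\Lambda$ dyadic levels. Each level contributes the martingale $\sum_{\mathcal T}\sum_{t\in\mathcal T'}Y_{\mathcal T}Y_t'^*$. By (S.7), its variations are bounded in the semidefinite order by

$$\sum_{\mathcal T}Y_{\mathcal T}\,\mathrm{diag}(\|H_j'\|_{\rm F}^2)\,Y_{\mathcal T}^*\qquad\text{and}\qquad\sum_j\Big(\sum_{\mathcal T}\|Y_{\mathcal T,j}\|^2\Big)H_j'H_j'^*.$$

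Both have norm at most $C\Lambda\varsigma^2$, by (S.8) applied to $(\|H_j'\|_{\rm F}H_j)_j$ and to $H$.

Multiply each increment by the predictable indicator of $\|Y_{\mathcal T}\|^2\le C\Lambda[H]^2$. This changes nothing on the event (S.8), and it bounds the increments by $C(\Lambda b/n)^{1/2}[H][H']$. Freedman's inequality then bounds each level by $C\Lambda\varsigma+C\Lambda^{3/2}(b/n)^{1/2}[H][H']$. Sum over the levels. The third sum is handled by exchanging $H$ and $H'$. $\square$

The next lemma is a block version of the leverage score reweighting of Cohen et al. (2015).

**Lemma S.7.** *For $\lambda,\alpha>0$ there are deterministic $\omega_j\in(0,1]$ with the following property. If $\Gamma=\lambda I+\sum_j\omega_j^2\Phi_j\Phi_j^*$ and $H_j=\omega_j\Gamma^{-1/2}\Phi_j$, then $\|H_j\|_{\rm F}^2\le\alpha$ for all $j$, and $T_0=\{j:\omega_j<1\}$ has at most $r/\alpha$ elements.*

*Proof.* Maximize $\alpha\sum_j\log\omega_j^2-\log\det\Gamma$ over $(0,1]^n$. As $\Gamma\succeq\lambda I$, the objective tends to $-\infty$ when any $\omega_j\to0$, so a maximizer exists. The derivative in $\log\omega_j^2$ is $\alpha-\|H_j\|_{\rm F}^2$. At the maximizer it is nonnegative, and it vanishes for $j\in T_0$. Finally, $\sum_j\|H_j\|_{\rm F}^2\le r$. $\square$

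We can now complete the proof of Theorem 2.

**Step 1: the remainder.** Since $\vartheta$ is a random linear function of $v$, there is a deterministic $\lambda>0$ such that, with probability at least $1-\delta$,

$$\lambda\|\vartheta\|^2\le n\|v\|^2/(8\kappa^2)\qquad\text{for all }v.$$

Apply Lemma S.7 with this $\lambda$ and $\alpha=c\Lambda^{-4}$. Then $[H]\le1$ and $|T_0|\le Cp\Lambda^4\le n/(2w)$. Put $\nu^2=\vartheta^\top\Gamma\vartheta$. By (S.4),

$$\nu^2=\lambda\|\vartheta\|^2+\sum_j\omega_j^2\|F_j\|^2\ge\sum_{j\notin T_0}\|F_j\|^2\ge\frac{n\|v\|^2}{2\kappa^2}.$$

In particular $\lambda\|\vartheta\|^2\le\nu^2/4$. Note also that $\omega_jF_j=\vartheta^\top\Gamma^{1/2}H_j$ and $\|\vartheta^\top\Gamma^{1/2}\|=\nu$. We verify Lemma S.2 with $N=b\Lambda^5$.

Apply Lemma S.6(ii) with $H'=H$, so that $\varsigma\le\alpha^{1/2}$. The bound is at most $1/2$ when $c$ is small and $n\ge Cb\Lambda^5$. Therefore

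$$\|s\|^2\ge\sum_j\omega_j^2|F_j\xi_j|^2\ge\tfrac34\nu^2-\tfrac12\nu^2=\tfrac14\nu^2,$$

which gives (a).

Next take $H'=U$. Then $[U]\le\kappa n^{1/2}$ and $\varsigma\le\kappa r^{1/2}$. The left side of (b) is thus at most $C\kappa(b\Lambda^5)^{1/2}\nu\le C\kappa N^{1/2}\|s\|$.

Finally, $\sum_j(1-\omega_j)\le|T_0|\le CN$. Lemma S.6(i) for the array $(U_j1\{j\in T_0\})_j$ gives $\sum_{j\in T_0}|g_j\xi_j|^2\le C\kappa^2p\Lambda^5$ for all unit $a$. This proves (c).

By (S.2), $\|R_h\|\le C\kappa^2b\Lambda^5/n$.

**Step 2: the leading term.** By (3), $\sum_{t\in\mathcal I}(u_tu_{t-h}^\top-\Theta_h)$ is a sum of $(k+1)^2$ terms $B_i^\top ZB_{i'}$. Here $\|B_i\|\le\kappa$, and $Z$ or its transpose has the form $\sum_t(\varepsilon_t\varepsilon_{t-l}^\top-1\{l=0\}I)$, summed over an interval, with $0\le l\le2k$. These are martingales with increments of norm at most $4b$.

For $l=0$, Lemma S.5 bounds the variations by $CK^4pn\le Cb^2$. Freedman's inequality gives $\|Z\|\le Cb\Lambda$. Applied to the interval $[n]$, it also gives $\|\sum_{t=1}^n\varepsilon_t\varepsilon_t^\top\|\le2n$.

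For $l\ge1$, the variations are $\sum_t\|\varepsilon_{t-l}\|^2I$ and $p\sum_t\varepsilon_{t-l}\varepsilon_{t-l}^\top$. On the preceding event both have norm at most $2pn\le b^2$. So again $\|Z\|\le Cb\Lambda$.

Substituting both steps into (5) yields

$$\|\widehat\Theta_h-\Theta_h\|\le C\kappa^2\frac{b\Lambda^5}n\le CK^2\kappa^2\Lambda^5\sqrt{\frac p{n\delta}}.\qquad\square$$
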